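\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\tSL}{\widetilde{\operatorname{SL}}_2(\mathbb{R})}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Ribbon cobordisms and left-orderability]{Ribbon cobordisms, left-orderability and Galois conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if there is a ribbon homology cobordism from a Seifert fibred homology sphere, other than $S^3$ or the Poincar\'e sphere, to an irreducible 3-manifold $Y$, then $\pi_1(Y)$ is left-orderable. The lower end may be replaced by any 3-manifold with a non-trivial $\tSL$ representation defined over a quaternion division algebra. The proof rests on a version of the Gerstenhaber--Rothaus theorem for $\SL_2(\bR)$: an odd count of solutions in $\SU(2)$ forces a solution over a field extension of odd degree. A second use of this principle shows that the $n$-fold cyclic branched cover of an arbitrary prime knot has left-orderable fundamental group whenever the Alexander polynomial takes both signs on the primitive $n$th roots of unity.
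\end{abstract}

\maketitle

\section{Introduction}

A non-trivial group is \emph{left-orderable} if it carries a total order preserved by left multiplication. The example that matters here is $\tSL$, the universal cover of $\PSL_2(\bR)$, which is left-orderable because it acts faithfully on the line. The L-space conjecture of Boyer, Gordon and Watson \cite{BGW} predicts that an irreducible rational homology 3-sphere has left-orderable fundamental group exactly when it is not a Heegaard Floer L-space.

Cutting along tori has been an effective way to produce the predicted orders. Clay, Lidman and Watson \cite{CLW} used it for graph manifold integer homology spheres. The conjecture was later settled for all graph manifolds \cite{BC,HRRW}, and all irreducible toroidal integer homology spheres are now known to have left-orderable groups \cite{BGH}. For hyperbolic manifolds one usually looks for representations to $\tSL$ instead. These are hard to find by general arguments, because the target is not compact and solutions of equations can escape to infinity.

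Ribbon cobordisms show the difficulty clearly. A \emph{ribbon homology cobordism} from $Y_-$ to $Y_+$ is a cobordism $W$, built on $Y_-\times I$ from 1- and 2-handles, with $H_*(W,Y_-;\bZ)=0$. Daemi, Lidman, Vela-Vick and Wong \cite{DLVW} proved that the Heegaard Floer homology of $Y_-$ is then a summand of that of $Y_+$. So if $Y_-$ is not an L-space, neither is $Y_+$, and the conjecture requires left-orderability to pass from $Y_-$ to an irreducible $Y_+$. Representations to compact connected Lie groups do pass from $Y_-$ to $Y_+$, by a theorem of Gerstenhaber and Rothaus \cite{GR}; see \cite{Gordon,DLVW}. But such representations do not give orders. We show that compactness can be replaced by an arithmetic condition.

\begin{definition}
A homomorphism $G\to\tSL$ is \emph{anisotropic} if there are a subfield $k\subset\bR$ and a $k$-subalgebra $A\subset M_2(\bR)$, which is a quaternion division algebra over $k$, such that $A$ contains the image of $G$ in $\SL_2(\bR)$.
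\end{definition}

For example, this holds if the representation to $\SL_2(\bR)$ is Galois conjugate to an irreducible representation to $\SU(2)$. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $W$ be a ribbon homology cobordism from $Y_-$ to an irreducible 3-manifold $Y_+$. If there is a non-trivial anisotropic homomorphism $\pi_1(Y_-)\to\tSL$, then $\pi_1(Y_+)$ is left-orderable.

The hypothesis holds if $Y_-$ is a Seifert fibred integer homology sphere other than $S^3$ and $\Sigma(2,3,5)$, or admits a map of non-zero degree to one.
\end{theorem}

There is no restriction on the number of handles, on their attaching maps, or on the geometry of $Y_+$. The same method gives a criterion for the cyclic branched covers $\Sigma_n(K)$ of a knot $K$, whose orderability was studied in \cite{DPT,CLW,GL}.

\begin{theorem}\label{thm:covers}
Let $K$ be a prime knot in $S^3$. If the symmetrized Alexander polynomial $\Delta_K$ takes both a positive and a negative value on the primitive $n$th roots of unity, then $\pi_1(\Sigma_n(K))$ is left-orderable.
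\end{theorem}

The closest earlier result is due to Dunfield and Rasmussen \cite{DR}. They compare signed counts of $\SU(2)$ and $\SL_2(\bR)$ representations, and their work gives Theorem \ref{thm:covers} for knots whose exteriors contain no closed essential surface. That hypothesis supplies compactness, and we do without it. The local deformations of Culler--Dunfield \cite{CD} and Herald--Zhang \cite{HZ} also produce real representations, but only in a neighbourhood of unspecified size of a root of $\Delta_K$. Real places of trace fields have been used to order 3-manifold groups before, for instance in \cite{CD}. Here the required real place comes from the parity of an $\SU(2)$ count.

These results do not settle the L-space conjecture, and we do not know whether Theorem \ref{thm:main} holds for every left-orderable $\pi_1(Y_-)$.

\subsection*{A remark on conventions} The manifolds $Y$ and $Y_\pm$ are closed, connected and oriented. We normalize $\Delta_K(t)=\Delta_K(t^{-1})$ and $\Delta_K(1)=1$, so that $\Delta_K$ is real on the unit circle. The centre of $\tSL$ is generated by an element $z$ of translation number $1$, and $\SL_2(\bR)=\tSL/\langle z^2\rangle$.

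\subsection*{Organization} Section \ref{sec:algebra} contains the two algebraic parity statements. Theorems \ref{thm:main} and \ref{thm:covers} are deduced from them in Section \ref{sec:proofs}. Section \ref{sec:examples} gives applications to Dehn surgery and to knots of genus one.

\section{Algebraic tools and background}\label{sec:algebra}

All of our orders are obtained through the following criterion.

\begin{theorem}[Boyer--Rolfsen--Wiest {\cite[Theorem 1.1]{BRW}}]\label{thm:BRW}
If $Y$ is irreducible and $\pi_1(Y)$ has a non-trivial homomorphism to a left-orderable group, then $\pi_1(Y)$ is left-orderable.
\end{theorem}

Let $F_n$ be the free group on $x_1,\dots,x_n$. A \emph{system} over a group $G$ is a list of words $w_1,\dots,w_n\in G*F_n$. Its \emph{exponent matrix} $E$ records the exponent sum of each $x_i$ in each $w_j$. We need the degree computation underlying the Gerstenhaber--Rothaus theorem.

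\begin{theorem}[Gerstenhaber--Rothaus \cite{GR}]\label{thm:GR}
For any system over $\SU(2)$, the map $(w_1,\dots,w_n)\colon\SU(2)^n\to\SU(2)^n$ has degree $\det E$.
\end{theorem}

A recent preprint \cite{OAI} shows that a system with $\det E\neq0$ over any group is solvable in some larger group. For our purposes the larger group must act on the line. The next theorem provides this control. For a quaternion algebra $A$, let $A^1$ denote the group of elements of reduced norm $1$.

\begin{theorem}\label{thm:odd}
Let $A$ be a quaternion division algebra over a field $k$ of characteristic zero. Every system over $A^1$ with $\det E$ odd has a solution in $(A\otimes_k l)^1$ for some finite extension $l/k$ of odd degree.
\end{theorem}

\begin{proof}
Write each word so that it ends with a coefficient, inserting a $1$ if necessary. Replace every occurrence of a coefficient by its own variable. This gives words $w_j(x,c)$ in the unknowns $x=(x_1,\dots,x_n)$ and parameters $c=(c_1,\dots,c_m)$. Let $H$ be the algebraic group over $k$ with $H(k)=A^1$, and let $c^0\in H(k)^m$ be the original list of coefficients. Put
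\[
V=\{(x,c)\in H^n\times H^m : w_1(x,c)=\dots=w_n(x,c)=1\},
\]
and let $\pi\colon V\to H^m$ be the projection to $c$. Solving each equation for its last parameter shows that $V\cong H^m$. In particular, $V$ is smooth and geometrically irreducible of dimension $3m$.

We first show that $\pi$ is dominant and has odd degree. Over an algebraic closure of $k$ we have $H\cong\SL_2$, and $\pi$ becomes a base change of the corresponding morphism for $\SL_2$ over $\bQ$. So this assertion can be checked for $\SL_2(\bC)$. By Theorem \ref{thm:GR}, the image of $\pi$ contains the Zariski dense set $\SU(2)^m$. Thus $\pi$ is dominant, and it is finite \'etale, of some degree $d$, over a dense open set.

Choose $c\in\SU(2)^m$ in that open set. There are exactly $d$ solutions $x\in\SL_2(\bC)^n$, and the derivative of $x\mapsto w(x,c)$ is invertible at each of them. At a unitary solution, this derivative is the complexification of the derivative of the restricted map $\SU(2)^n\to\SU(2)^n$. The identity is therefore a regular value of the restricted map, and the number of unitary solutions is congruent to $\det E$ modulo $2$. The involutive automorphism $g\mapsto(g^*)^{-1}$ of $\SL_2(\bC)$ fixes $c$ and pairs off the non-unitary solutions. Hence $d$ is odd.

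Now return to $k$, and let $U\subset H^m$ be a dense open set over which $\pi$ is finite \'etale. There is a point $c(\varepsilon)\in H(k[[\varepsilon]])^m$ with $c(0)=c^0$ which lies in $U$ over the field $F=k((\varepsilon))$. Indeed, the completed local ring of $H^m$ at $c^0$ is a power series ring $k[[t_1,\dots,t_{3m}]]$. A non-zero regular function vanishing outside $U$ remains non-zero after a substitution $t_i=a_i\varepsilon$ with suitable $a_i\in k$.

The fibre of $\pi$ over this $F$-point is the spectrum of a product of fields whose degrees over $F$ sum to $d$. One of them, say $F'$, has odd degree. We obtain elements $x_i\in(A\otimes_kF')^1$ with $w_j(x,c(\varepsilon))=1$ for all $j$. The field $F'$ is complete for a discrete valuation. Let $\mathcal O$ be its valuation ring and $l$ its residue field. Then $[l:k]$ divides $[F':F]$, so it is odd. Every finite extension that splits $A$ has even degree, so $A\otimes_kl$ is a division algebra.

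We claim that each $x_i$ lies in $A\otimes_k\mathcal O$. If not, multiplying $x_i$ by a positive power of a uniformizer gives an element of $A\otimes_k\mathcal O$ whose reduction is non-zero and has norm $0$. This is impossible in a division algebra. The inverse of $x_i$ is its quaternion conjugate, so it also lies in $A\otimes_k\mathcal O$. Reducing the equations modulo the maximal ideal of $\mathcal O$ gives a solution of $w_j(x,c^0)=1$ in $(A\otimes_kl)^1$.
\end{proof}

The last step is the familiar valuation-theoretic argument associated with Springer's theorems on anisotropic quadratic forms. It is the only place where we use that $A$ is a division algebra.

\begin{corollary}\label{cor:extend}
Let $\widehat G=(G*F_n)/\langle\langle w_1,\dots,w_n\rangle\rangle$, where $\det E=\pm1$. Every anisotropic homomorphism $\rho\colon G\to\tSL$ extends to an anisotropic homomorphism $\widehat G\to\tSL$.
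\end{corollary}

\begin{proof}
Let $k\subset\bR$ and $A\subset M_2(\bR)$ be as in the definition. The reduced norm of $A$ is the determinant, so $\rho$ turns the $w_j$ into a system over $A^1$. Take $l$ from Theorem \ref{thm:odd}. A primitive element of $l/k$ has a minimal polynomial of odd degree, which has a real root. Thus $l$ embeds in $\bR$ over $k$. The division algebra $A\otimes_kl$ then embeds in $M_2(\bR)$, and the solution lies in $\SL_2(\bR)^n$.

Choose lifts $\tilde x_i\in\tSL$ of the solution. Evaluating the coefficients by $\rho$, we find $w_j(\tilde x)=z^{2m_j}$ for some integers $m_j$. Since $E$ is invertible over $\bZ$, multiplying the $\tilde x_i$ by suitable powers of $z^2$ makes every $m_j$ zero.
\end{proof}

Our second tool compares intersection numbers at different real places. It is in the spirit of the Borel--Haefliger cycle map \cite{BH}. We give a direct proof, since our varieties are not complete and our intersections may have excess dimension. For a variety $U$ over $k$ and an embedding $\sigma\colon k\to\bR$, write $U_\sigma(\bR)$ for the resulting set of real points.

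\begin{proposition}\label{prop:parity}
Let $U$ be a smooth affine variety over a number field $k$, with smooth closed subvarieties $\Lambda$ and $\Gamma$. Suppose that all three have pure dimension and that $\dim\Lambda+\dim\Gamma=\dim U$. Put $Z=\Lambda\cap\Gamma$. Then the mod $2$ intersection number of $\Lambda_\sigma(\bR)$ and $\Gamma_\sigma(\bR)$ in $U_\sigma(\bR)$ is the same for all $\sigma$ such that $Z_\sigma(\bR)$ is compact.
\end{proposition}

\begin{proof}
Embed $U$ as a closed subvariety of $\bA^m$. As $U$ is affine, its tangent bundle has a complement $N$ in the trivial bundle $U\times\bA^m$. The variety $V=\Lambda\times N|_\Gamma$ is smooth of dimension $m$. Define
\[
f\colon V\to\bA^m,\qquad f(\lambda,\gamma,\nu)=\lambda-\gamma-\nu .
\]
The addition map $N\to\bA^m$ is \'etale along the zero section, so the zero section is open and closed in the preimage of $U$. Consequently $f^{-1}(0)\cap\{\nu=0\}$, which we identify with $Z$, is open and closed in $f^{-1}(0)$.

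Suppose that $Z_\sigma(\bR)$ is compact. Choose a compact neighbourhood $\Omega$ of it in $V_\sigma(\bR)$ containing no other zero of $f$. By the tubular neighbourhood theorem, the intersection number in the statement is the mod $2$ degree of $f|_\Omega$ at $0$.

Choose $a\in k^m$ outside the Zariski closure of the critical values of $f$. Then $ta$ is a regular value for all but finitely many $t$. Let $C$ be the union of those irreducible components of $\{(v,t):f(v)=ta\}$ that dominate the $t$-line. It is a curve, possibly empty. Let $\widetilde C$ be its normalization, and put
\[
e=\sum_P\operatorname{ord}_P(t),
\]
where $P$ runs over the finitely many geometric points of $\widetilde C$ above $Z\times\{0\}$. This integer does not depend on $\sigma$.

Extend scalars to $\bC$ through $\sigma$. For small real $t>0$, the branches at the points $P$ contain exactly $e$ solutions of $f(v)=ta$. Complex conjugation permutes these solutions, so the number of real ones is congruent to $e$ modulo $2$. As $t\to0$ the real ones approach $Z_\sigma(\bR)$, so they lie in $\Omega$ for small $t$. Conversely, for small $t>0$ every solution in $\Omega$ lies on $C$. Such solutions can accumulate, as $t\to0$, only at points of $Z$. Since $\Omega$ is compact and $\widetilde C\to C$ is finite, they lie on the chosen branches. The degree of $f|_\Omega$ is therefore $e$ modulo $2$.
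\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:covers}}\label{sec:proofs}

\subsection{Anisotropic representations of triangle groups}

We recall a standard way of recognizing division algebras; compare \cite[Chapter 3]{MR}.

\begin{lemma}\label{lem:symbol}
Let $X,Y\in\SL_2(\bR)$ have $\tr X=2c_1$, $\tr Y=2c_2$ and $\tr XY=-2c_3$. Put $k=\bQ(c_1,c_2,c_3)$ and
\[
D=c_1^2+c_2^2+c_3^2+2c_1c_2c_3-1 .
\]
If some embedding $\sigma\colon k\to\bR$ satisfies $\sigma(c_1)^2<1$ and $\sigma(D)<0$, then the $k$-algebra generated by $X$ and $Y$ is a quaternion division algebra.
\end{lemma}

\begin{proof}
By the Cayley--Hamilton identities, this algebra is spanned by $1,X,Y,XY$. The elements $i=X-c_1$ and $j=XY-YX$ anticommute, and
\[
i^2=c_1^2-1,\qquad j^2=\tr(XYX^{-1}Y^{-1})-2=4D .
\]
Both squares are negative under $\sigma$. So the algebra is a quaternion algebra that becomes Hamilton's quaternions after extending scalars by $\sigma$.
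\end{proof}

Consider a hyperbolic triangle with angles $\pi\theta_1,\pi\theta_2,\pi\theta_3$. The rotations through twice these angles about its vertices, taken in the appropriate order, have product $1$. Their lifts with translation numbers $\theta_1,\theta_2,\theta_3$ have product $z$. The images in $\SL_2(\bR)$ of the first two lifts are matrices $X,Y$ as in Lemma \ref{lem:symbol}, with $c_i=\cos\pi\theta_i$.

\begin{proposition}\label{prop:seifert}
If $Y$ is a Seifert fibred integer homology sphere other than $S^3$ and $\Sigma(2,3,5)$, there is an anisotropic homomorphism $\pi_1(Y)\to\tSL$ with infinite image.
\end{proposition}

\begin{proof}
The base orbifold of $Y$ is a sphere with at least three cone points, whose orders are pairwise coprime. Let $a_1,a_2,a_3$ be the three largest orders. They are not $2,3,5$, so $\sum1/a_i<1$. Killing the fibre and the generators at the other cone points maps $\pi_1(Y)$ onto the $(a_1,a_2,a_3)$ triangle group in $\PSL_2(\bR)$. This homomorphism lifts to $\tSL$ because $H^2(Y;\bZ)=0$. It remains to verify the hypothesis of Lemma \ref{lem:symbol} for $c_i=\cos(\pi/a_i)$.

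Let $t_i$ be any unit modulo $2a_i$, for $i=1,2,3$. By the Chinese remainder theorem there is an embedding with $\sigma(c_i)=\cos(\pi t_i/a_i)$ for all three $i$. For an order $a$, choose $t$ as follows:
\[
\begin{array}{c|c|c}
a & t & |\cos(\pi t/a)|\\ \hline
\text{odd} & \text{whichever of }(a\pm1)/2\text{ is odd} & \sin(\pi/2a)\\
2 & 1 & 0\\
a\equiv0 \pmod 4 & a/2-1 & \sin(\pi/a)\\
a\equiv2\pmod 4,\ a\ge6 & a/2-2 & \sin(2\pi/a)
\end{array}
\]
For odd $a$, the square of the last entry is $1/4$ if $a=3$, less than $1/10$ if $a=5$, and less than $1/20$ if $a\geq7$. For even $a$ it is at most $1/2$, except that it is $3/4$ when $a=6$.

If all the $a_i$ are odd, then $\sum\sigma(c_i)^2<2/5$ and $2|\sigma(c_1c_2c_3)|\le1/4$, so $\sigma(D)<0$. Otherwise exactly one $a_i$ is even. Replacing its $t_i$ by $a_i-t_i$ changes the sign of $\sigma(c_i)$, so we may assume that $\sigma(c_1c_2c_3)\le0$. If the even order is not $6$, then $\sum\sigma(c_i)^2<1/2+1/4+1/10<1$. If it is $6$, neither of the other orders is $3$, and $\sum\sigma(c_i)^2<3/4+1/10+1/20<1$. In both cases $\sigma(D)<0$.
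\end{proof}

\subsection{Ribbon cobordisms and the proof of Theorem \ref{thm:main}}

We prove a slightly stronger statement, in which $Y_+$ may be reducible.

\begin{theorem}\label{thm:general}
Let $W$ be a ribbon homology cobordism from $Y_-$ to $Y_+$. For every anisotropic $\rho_-\colon\pi_1(Y_-)\to\tSL$ there is an anisotropic $\rho_+\colon\pi_1(Y_+)\to\tSL$ whose image contains the image of $\rho_-$.
\end{theorem}

\begin{proof}
Since $H_*(W,Y_-;\bZ)=0$, there are equally many 1-handles and 2-handles, say $n$ of each. The handle decomposition gives
\[
\pi_1(W)=(\pi_1(Y_-)*F_n)/\langle\langle w_1,\dots,w_n\rangle\rangle .
\]
The exponent matrix is the differential in the relative handle chain complex, so its determinant is $\pm1$. By Corollary \ref{cor:extend}, $\rho_-$ has an anisotropic extension to $\pi_1(W)$. Viewed from $Y_+$, the cobordism has only 2- and 3-handles, so $\pi_1(Y_+)\to\pi_1(W)$ is onto. Let $\rho_+$ be the composition.
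\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion follows from Theorems \ref{thm:general} and \ref{thm:BRW}. The second follows from Proposition \ref{prop:seifert}, because a map of non-zero degree induces a homomorphism of fundamental groups whose image has finite index.
\end{proof}

\subsection{Input from the Casson--Lin invariant}

Present $K$ as the closure of a braid $\beta$ on $s$ strands, and regard $\beta$ as an automorphism of $F_s$. Let
\[
\Pi=\langle x_1,\dots,x_s,y_1,\dots,y_s\mid x_1\cdots x_s=y_1\cdots y_s\rangle .
\]
There are two surjections $\Pi\to F_s$ fixing the $x_i$, given by $y_i\mapsto x_i$ and by $y_i\mapsto\beta(x_i)$. Their pushout is the knot group $G_K$.

Fix $\alpha\in(0,\pi)$. The conjugacy classes of irreducible representations $\Pi\to\SU(2)$ in which every generator has trace $2\cos\alpha$ form a manifold of dimension $4s-6$. Those factoring through the two surjections form submanifolds $\widehat\Lambda^\alpha$ and $\widehat\Gamma^\alpha$ of dimension $2s-3$. The following theorem extends Lin's result \cite{Lin} for $\alpha=\pi/2$; a gauge-theoretic version is due to Herald \cite{Herald}.

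\begin{theorem}[Heusener--Kroll \cite{HK}]\label{thm:HK}
If $\Delta_K(e^{2i\alpha})\ne0$, then $\widehat\Lambda^\alpha\cap\widehat\Gamma^\alpha$ is compact. The intersection number of $\widehat\Lambda^\alpha$ and $\widehat\Gamma^\alpha$ is, up to sign, half the Tristram--Levine signature of $K$ at $e^{2i\alpha}$.
\end{theorem}

Half of this signature is even when $\Delta_K(e^{2i\alpha})>0$ and odd when $\Delta_K(e^{2i\alpha})<0$, as one sees by taking the determinant of the Hermitian form that defines it.

\begin{proposition}\label{prop:real}
Suppose that $\Delta_K$ takes both signs on the primitive $n$th roots of unity. Then there is an irreducible representation $G_K\to\SL_2(\bR)$ sending a meridian to a matrix whose eigenvalues are primitive $2n$th roots of unity.
\end{proposition}

\begin{proof}
The hypothesis forces $n\geq3$. By Galois conjugation, it also implies that $\Delta_K$ vanishes at no primitive $n$th root of unity. Put $\tau=2\cos(\pi/n)$ and $k=\bQ(\tau)$. The embeddings $\sigma\colon k\to\bR$ send $\tau$ to the numbers $2\cos\alpha$ with $\alpha\in(0,\pi)$ and $e^{i\alpha}$ a primitive $2n$th root of unity. The corresponding $e^{2i\alpha}$ give all primitive $n$th roots of unity, up to complex conjugation.

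Let $\mathcal X$ be the affine $k$-variety of $\SL_2$ characters of $\Pi$ taking the value $\tau$ on every generator. Its locus of irreducible characters is smooth of dimension $4s-6$, since the defining product map is a submersion at irreducible representations. The two surjections determine smooth closed subvarieties $\Lambda$ and $\Gamma$ of this locus, each of dimension $2s-3$. Their intersection $Z$ consists of the irreducible characters of $G_K$ with meridional trace $\tau$.

The set $Z$ is closed in $\mathcal X$. Indeed, its closure consists of characters of $G_K$. A reducible character of $G_K$ with meridional eigenvalue $u$ can be a limit of irreducible characters only if $\Delta_K(u^2)=0$; see \cite[Section 6]{CCGLS}. Thus there is a regular function on $\mathcal X$, defined over $k$, equal to $1$ on $Z$ and to $0$ on the reducible characters. Let $U$ be the set where it is non-zero. Then $U$ is smooth, affine and contains $Z$. Replace $\Lambda$ and $\Gamma$ by their intersections with $U$.

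A real irreducible character comes from exactly one of $\SU(2)$ and $\SL_2(\bR)$ \cite[Proposition III.1.1]{MS}, and its type is locally constant. Suppose that the conclusion of the proposition fails. Then, for every $\sigma$, all points of $Z_\sigma(\bR)$ are unitary. So $Z_\sigma(\bR)$ is the compact set $\widehat\Lambda^\alpha\cap\widehat\Gamma^\alpha$, where $\sigma(\tau)=2\cos\alpha$. Near this set, $U_\sigma(\bR)$, $\Lambda_\sigma(\bR)$ and $\Gamma_\sigma(\bR)$ coincide with the three manifolds used in Theorem \ref{thm:HK}.

By Proposition \ref{prop:parity}, the parity of their intersection number is independent of $\sigma$. Hence so is the sign of $\Delta_K(e^{2i\alpha})$, contrary to the hypothesis.
\end{proof}

The passage from this representation to an order is due to Hu \cite{Hu}. We include the short argument.

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Since $H^2(G_K;\bZ)=0$, the representation of Proposition \ref{prop:real} lifts to $\rho\colon G_K\to\tSL$. For a meridian $\mu$ we have $\rho(\mu)^n=z^j$ for some $j\in\bZ$. Let $\varphi\colon G_K\to\bZ$ be the abelianization, with $\varphi(\mu)=1$. On the subgroup $\varphi^{-1}(n\bZ)$, the formula
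\[
g\longmapsto\rho(g)\,z^{-j\varphi(g)/n}
\]
defines a homomorphism that kills $\mu^n$. It therefore factors through $\pi_1(\Sigma_n(K))$. It agrees with $\rho$ on $[G_K,G_K]$, so it is non-trivial. As $K$ is prime, $\Sigma_n(K)$ is irreducible \cite{Plotnick}, and Theorem \ref{thm:BRW} applies.
\end{proof}

\section{Examples, consequences and questions}\label{sec:examples}

\subsection{Ribbon concordance and Dehn surgery}

A \emph{ribbon concordance} from $K_-$ to $K_+$ is a concordance made only of births and saddles. Its exterior is built on the exterior of $K_-$ from 1- and 2-handles \cite{Gordon}. Filling it in gives a ribbon homology cobordism from $S^3_r(K_-)$ to $S^3_r(K_+)$ for every slope $r$.

Let $T_{a,b}$ be a non-trivial positive torus knot, and put $m=ab-a-b=2g(T_{a,b})-1$. The surgeries on $T_{a,b}$ that are not L-spaces are those with $r<m$. Their orderability persists under ribbon concordance, with at most finitely many exceptions.

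\begin{theorem}\label{thm:surgery}
There is a finite set $S_{a,b}\subset\bQ$ with the following property. Suppose that there is a ribbon concordance from $T_{a,b}\#J$ to $K$, where $J$ is any knot, possibly trivial. If $r<m$, $r\notin S_{a,b}$ and $S^3_r(K)$ is irreducible, then $\pi_1(S^3_r(K))$ is left-orderable. For the trefoil one may take $S_{2,3}=\emptyset$.
\end{theorem}

\begin{proof}
For $r=0$ the group maps onto $\bZ$, so assume that $r\neq0$. There is a degree one map $S^3_r(T_{a,b}\#J)\to S^3_r(T_{a,b})$. By Theorem \ref{thm:main}, it suffices to find a non-trivial anisotropic representation of $\pi_1(S^3_r(T_{a,b}))$.

The group of $T_{a,b}$ is $\langle u,v\mid u^a=v^b\rangle$, with meridian $\mu=u^iv^j$, where $ib+ja=1$, and longitude $\lambda=u^a\mu^{-ab}$. For $0<\theta<m/ab$ there is a hyperbolic triangle with angles $\pi/a,\pi/b,\pi\theta$. It gives $x,y\in\tSL$ with $x^a=y^b=z$, such that $xy$ is elliptic with translation number $1-\theta$. Define
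\[
\rho(u)=x^{a+b},\qquad \rho(v)=y^{a+b}.
\]
Then $\rho(\mu)=xy$, and $\rho(\lambda)$ has translation number $ab\theta-m$. Both lie in a single elliptic one-parameter subgroup, on which translation number is an isomorphism to $\bR$. Thus $\rho$ kills the slope $(m-ab\theta)/(1-\theta)$. If $\varphi$ is the abelianization, the twisted representation $z^{-\varphi}\rho$ kills the slope $ab-m/\theta$. As $\theta$ runs over the rationals in $(0,m/ab)$, these two expressions give all rational slopes in $(0,m)$ and in $(-\infty,0)$.

We apply Lemma \ref{lem:symbol} with $c_1=\cos(\pi/a)$, $c_2=\cos(\pi/b)$ and $c_3=\cos\pi\theta$. Here
\[
D=\bigl(c_3+\cos(\pi/a+\pi/b)\bigr)\bigl(c_3+\cos(\pi/a-\pi/b)\bigr),
\]
which is negative when $c_3$ lies in a certain non-empty open subinterval of $(-1,1)$. Over the fixed number field $\bQ(e^{i\pi/ab})$, the conjugates of a root of unity become equidistributed in the circle as its order tends to infinity. (This follows from Weyl's criterion and the usual bound for Gauss sums.) Hence, for all but finitely many rational $\theta$, some embedding fixes $c_1$ and $c_2$ and makes $D$ negative.

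For the trefoil, $D=(2\cos2\pi\theta-1)/4$ and $0<\theta<1/6$. So $e^{2\pi i\theta}$ has order at least $7$, and it has at least four conjugates. Their sum is $0$ or $\pm1$. One of them therefore has real part at most $1/4$, and the corresponding embedding makes $D$ negative.
\end{proof}

By a theorem of Miyazaki \cite{Miyazaki}, there is a ribbon concordance from a connected sum of two knots to any band sum of the same knots. Thus, for example, every irreducible surgery of slope less than $1$ on a band sum of the right-handed trefoil with an arbitrary knot has left-orderable fundamental group, whatever the band.

\subsection{Branched covers of genus one knots}

Theorem \ref{thm:covers} gives explicit ranges of $n$. For two-bridge knots, bounds of the following kind were found by Hu \cite{Hu} and Tran \cite{Tran}.

\begin{corollary}
Let $K$ be any knot of genus one with $\Delta_K(t)=at-(2a-1)+at^{-1}$ and $a\geq1$. Then $\pi_1(\Sigma_n(K))$ is left-orderable for every
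\[
n>\frac{2\pi}{\arccos\left(1-\frac1{2a}\right)} .
\]
\end{corollary}

\begin{proof}
Knots of genus one are prime. The inequality gives $\Delta_K(e^{2\pi i/n})>0$ and $n\ge7$. As in the previous proof, some primitive $n$th root of unity has real part at most $1/4$, and $\Delta_K$ is negative there.
\end{proof}

\subsection{The scope of the method}

Let $Y_-$ be a graph manifold integer homology sphere, and choose one of its Seifert pieces. Pinching each complementary component to a solid torus gives a degree one map from $Y_-$ to a Seifert fibred homology sphere. So Theorem \ref{thm:main} applies to $Y_-$ unless every piece yields $S^3$ or $\Sigma(2,3,5)$. In the remaining toroidal cases, the orders of \cite{CLW} come from amalgamation and not from $\tSL$, and we have not shown that they pass to $Y_+$.

The parity hypothesis in Theorem \ref{thm:odd} cannot be weakened to $\det E\ne0$. A division algebra inside $M_2(\bR)$ can contain an element $g$ of norm $1$ and trace less than $-2$. The equation $x^2=g$ then has no solution in $\SL_2(\bR)$, and so none over an extension of odd degree.

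Finally, a homology cobordism with 3-handles gives more equations than unknowns, so Theorem \ref{thm:odd} does not apply to it. Instanton theory nevertheless forces $\SU(2)$ representations to extend over many such cobordisms. This suggests a question that we leave open: does every irreducible homology sphere that is smoothly homology cobordant to $\Sigma(2,3,7)$ have an irreducible representation to $\SL_2(\bR)$?

\end{document}
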